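\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{tcolorbox}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\ti}{\widetilde{O}}
\newcommand{\Recolor}{\textup{\textsc{Recolor}}}
\newcommand{\Move}{\textup{\textsc{Move}}}

\title{\Large Fully Dynamic $(\Delta+1)$-Coloring Without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of maximum degree $\Delta$ can be kept properly $(\Delta+1)$-colored under edge insertions and deletions in constant amortized time, as long as the updates are fixed in advance. For an \textbf{adaptive} adversary, the first update time sublinear in the number $n$ of vertices was the $\ti(n^{8/9})$ bound of Behnezhad, Rajaraman, and Wasim. It has since been improved to $\ti(\sqrt n)$. All of these algorithms are randomized.

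\smallskip
We give a short proof of a stronger form of their theorem: there is a \textbf{deterministic} algorithm with amortized update time $O(\Delta^{2/3})\le O(n^{2/3})$.

\smallskip
The algorithm is a five-line recursive procedure that works on adjacency lists. It needs no sparse-dense decomposition, no sampling, and no phases. Its analysis consists of the pigeonhole principle and one potential function.
\end{abstract}

\section{Introduction}

In fully dynamic $(\Delta+1)$-coloring, an $n$-vertex graph of maximum degree at most $\Delta$ changes by one edge at a time, and we must keep a proper coloring with colors $1,\dots,\Delta+1$. The only troublesome update is the insertion of an edge whose endpoints have the same color. Looking at all neighbors of one endpoint reveals a free color in $O(\Delta)$ time, which is linear in $n$ for dense graphs.

An \emph{oblivious} adversary, who fixes the updates in advance, can rarely cause such a conflict if colors are chosen at random. This leads to $O(\log\Delta)$ amortized update time~\cite{BCHN18}, and even to $O(1)$~\cite{BGKLS22,HP22}. An \emph{adaptive} adversary sees the coloring and can aim every insertion at two vertices of the same color. Behnezhad, Rajaraman, and Wasim~\cite{BRW25} were the first to beat $O(n)$ in this setting. Their main theorem gives $\ti(n^{8/9})$ amortized update time with high probability. Flin and Halld\'orsson~\cite{FH25} lowered this to $\ti(n^{2/3})$, and Assadi and Yazdanyar~\cite{AY26} to $\ti(\sqrt n)$. All three proofs maintain a sparse-dense decomposition of the graph.

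The simplest earlier proof that we know is due to Gil and Halld\'orsson~\cite[Section~3]{GH26}, who reach $\ti(\sqrt n)$ without the decomposition and also make this bound worst-case. Their amortized algorithm runs in phases. Each phase samples a set of vertices, equips them with color histograms, orients the edges among them, and enlarges the set so as to preserve three degree invariants. The remaining vertices are recolored by random trials, which are analyzed with Bernstein's inequality. They note that no deterministic algorithm with $o(n)$ update time is known. This suggests the following question.

\begin{quote}
\emph{Can the linear barrier be broken by an elementary argument that uses no randomness, so that the adaptivity of the adversary plays no role?}
\end{quote}

\noindent\textbf{Our Contribution:} We show that it can.

\begin{tcolorbox}
\begin{restatable}{theorem}{mainthm}\label{thm:main}
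A proper $(\Delta+1)$-coloring of a fully dynamic graph can be maintained deterministically in $O(\Delta^{2/3})$ amortized time per update.
\end{restatable}
\end{tcolorbox}

The guarantee holds for every update sequence, and so it holds with probability one against an adaptive adversary. Since $\Delta^{2/3}\le n^{2/3}\le n^{8/9}$, Theorem~\ref{thm:main} implies the main theorem of~\cite{BRW25}, in the same model and for all $\Delta$. Our bound is also smaller than $\sqrt n$ when $\Delta<n^{3/4}$. For polynomially larger $\Delta$, the randomized algorithms of~\cite{AY26,GH26} remain faster.

The proof is self-contained, but it borrows two ideas. The first is to split the palette into blocks and to use the number of edges inside blocks as a potential. This goes back to a partition argument of Lov\'asz~\cite{Lov66}. Bhattacharya, Chakrabarty, Henzinger, and Nanongkai~\cite{BCHN18} made it dynamic and obtained deterministic algorithms with $4\Delta$ and $(1+o(1))\Delta$ colors. The second idea is to take a color that is held by a single neighbor, provided that this neighbor is easier to recolor. It also appears in~\cite{BCHN18}, and it is the basis of~\cite{GH26}, whose ``chosen'' vertices correspond to our mobile ones. Our addition is a weighted potential that combines the two ideas. It removes the need for extra colors in the first, and it replaces the sampling and the phases of~\cite{GH26} by a local rule.

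\section{Technical Overview}\label{sec:overview}

\subsection{Background on Splitting the Palette}

Divide the colors into $m$ blocks of about $b$ colors each. A vertex with fewer than $b$ neighbors in its own block can find a free color by inspecting only those neighbors. Any other vertex can spend $O(\Delta)$ time to move to the block in which it has the fewest neighbors. With $4\Delta$ colors, such a move reduces the number of edges inside blocks by $\Omega(b)$, while an insertion adds at most one. Hence moves are rare~\cite[Section~2.2]{BCHN18}. With $\Delta+1$ colors, a move may gain just one edge, which cannot pay for it.

\subsection{Mobile and Anchored Vertices}

We use two types of vertices. An \emph{anchored} vertex reports its block to all of its neighbors and seldom leaves it. A \emph{mobile} vertex changes blocks freely and reports only to its neighbors in the blocks that it leaves and enters.

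A mobile vertex with few mobile neighbors is easy to recolor. It inspects these neighbors, relies on the reports of the others, and so finds a block with a free color. An anchored vertex stays in its block, but it may take a color from one mobile neighbor, who is then recolored. To deny it a color therefore takes one anchored neighbor or two mobile ones. Accordingly, we give weight $2$ to edges between anchored vertices and weight $1$ to all other edges.

\subsection{Putting Everything Together}

An anchored vertex can fail only if it has weight at least $2b$ in its block. By becoming mobile and moving, it brings this weight down to at most $b$. A mobile vertex is slow only if it has many mobile neighbors, say more than $4m^2$. If it becomes anchored, its average weight per block is about $4m$ below $2b$. So in both cases the vertex should switch its type. If the potential charges $b-m$ for each mobile vertex, then both switches lower it by $m$. A switch takes $O(\Delta)$ time, and the update time is $O(\Delta/m+m^2)$. We take $m\approx\Delta^{1/3}$.

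\section{Preliminaries}\label{sec:prelim}

We use the model of~\cite{BRW25}. The graph has a fixed set of $n$ vertices and starts with no edges. A bound $\Delta$, with $1\le\Delta<n$, is given in advance and is never exceeded by any degree. The color $c(v)$ of each vertex $v$ is stored explicitly. Writing down the initial coloring takes $O(n)$ time. After that, amortized update time $T$ means that the first $t$ updates take $O(tT)$ time in total, for every $t$. We set
\[
m=\lfloor\Delta^{1/3}\rfloor
\qquad\text{and}\qquad
b=\lfloor(\Delta+1)/m\rfloor .
\]
Then $1\le m\le b$ and $\Delta/m<b+1$, and each of $b$, $m^2$, and $\Delta/m$ is $O(\Delta^{2/3})$.

\subsection{Organization of the Paper}

Section~\ref{sec:recolor} gives the recoloring procedure and proves it correct. Section~\ref{sec:potential} shows that its expensive steps are rare, and Section~\ref{sec:implementation} shows that its other steps are fast. Section~\ref{sec:final} deduces Theorem~\ref{thm:main}.

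\section{A Fully Dynamic \texorpdfstring{$(\Delta+1)$}{(D+1)}-Coloring Algorithm}\label{sec:algorithm}

Partition the $\Delta+1$ colors into \emph{blocks} $P_1,\dots,P_m$, each of size $b$ or $b+1$. Besides its color, every vertex $v$ has a block $\beta(v)\in\{1,\dots,m\}$ and a \emph{type}, which is \emph{anchored} or \emph{mobile}. We keep $c(v)\in P_{\beta(v)}$, except while $v$ is being recolored.

\begin{definition}[Weights and loads]
An edge has weight $2$ if both of its endpoints are anchored, and weight $1$ otherwise. The load $\ell_j(v)$ is the total weight of the edges from $v$ to neighbors $u$ with $\beta(u)=j$.
\end{definition}

\begin{definition}[Stuck vertices]
A vertex $v$ is stuck if it is anchored and $\ell_{\beta(v)}(v)\ge 2b$, or if it is mobile and has more than $4m^2$ mobile neighbors.
\end{definition}

\subsection{Recoloring a Vertex}\label{sec:recolor}

The operation $\Move(v)$ sets $\beta(v)$ to an index $j$ that minimizes $\ell_j(v)$, breaking ties in favor of a larger block. We call each execution of line~\ref{ln:switch} below a \emph{switch}.

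\begin{algorithm}[H]
\caption{$\Recolor(v)$}
\begin{algorithmic}[1]
\While{$v$ is stuck}\label{ln:test}
  \State Change the type of $v$, then call $\Move(v)$.\label{ln:switch}
\EndWhile
\State \textbf{if} $v$ is mobile \textbf{then} call $\Move(v)$.\label{ln:move}
\State $c(v)\gets$ a color $x\in P_{\beta(v)}$ minimizing the total weight of edges from $v$ to neighbors colored $x$.\label{ln:color}
\State \textbf{if} a neighbor $u$ of $v$ has $c(u)=c(v)$ \textbf{then} call $\Recolor(u)$.\label{ln:recurse}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:correct}
Suppose that $\Recolor(v)$ is called when every monochromatic edge contains $v$. Then after line~\ref{ln:color}, either the coloring is proper, or $v$ is anchored and the only monochromatic edge joins $v$ to a mobile vertex.
\end{lemma}

\begin{proof}
Let $j=\beta(v)$ at line~\ref{ln:color}. The neighbors of $v$ with a color in $P_j$ are exactly those in block $j$. So the weight minimized in that line is at most $\ell_j(v)/|P_j|$.

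Suppose that $v$ is anchored. It is not stuck, so $\ell_j(v)<2b\le 2|P_j|$, and the chosen color has weight at most $1$. This color is thus held by no anchored neighbor and by at most one mobile neighbor.

Suppose that $v$ is mobile. Its loads sum to at most $\Delta$ and the block sizes sum to $\Delta+1$, so $\ell_i(v)<|P_i|$ for some $i$. Line~\ref{ln:move} ensures that $\ell_j(v)\le\ell_i(v)$. If the two loads are equal, then $\ell_j(v)<|P_i|\le|P_j|$ by the tie-breaking rule. Otherwise $\ell_j(v)<|P_i|-1\le|P_j|$. In both cases the chosen color has weight $0$, so no neighbor holds it.
\end{proof}

\subsection{Bounding the Number of Switches}\label{sec:potential}

Define the potential
\[
\Phi=\sum_{\text{edges }uv:\ \beta(u)=\beta(v)}\operatorname{weight}(uv)\;+\;(b-m)\cdot(\text{number of mobile vertices}).
\]
It is nonnegative, since $b\ge m$.

\begin{lemma}\label{lem:potential}
Every switch decreases $\Phi$ by at least $m$, and no other step of $\Recolor$ increases $\Phi$.
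\end{lemma}

\begin{proof}
The terms of $\Phi$ that depend on the type or block of $v$ add up to
\[
\phi(v)=\begin{cases}
\ell_{\beta(v)}(v)&\text{if $v$ is anchored,}\\
\ell_{\beta(v)}(v)+b-m&\text{if $v$ is mobile.}
\end{cases}
\]
The loads of $v$ do not depend on $\beta(v)$, so line~\ref{ln:move} cannot increase $\phi(v)$. Colors do not affect $\Phi$. It remains to consider the two kinds of switches.

\emph{Anchored to mobile.} Before the switch, $\phi(v)\ge 2b$. Once $v$ is mobile, its least load is an integer that is at most $\Delta/m<b+1$. After the move we therefore have $\phi(v)\le b+(b-m)=2b-m$.

\emph{Mobile to anchored.} Let $d=\ell_{\beta(v)}(v)$ before the switch, so that $\phi(v)=d+b-m$. Let $\ell$ be the least load of $v$ once it is anchored. Anchoring at most doubles the weight of each edge, so the old block shows that
\[
\ell\le 2d .
\]
More than $4m^2$ edges at $v$ lead to mobile vertices and keep weight $1$. The loads of $v$ thus sum to less than $2\Delta-4m^2$, and
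\[
\ell<2\Delta/m-4m<2(b+1)-4m .
\]
Averaging the two bounds gives $\ell<d+b+1-2m$. As $\ell$ is an integer, after the move we have $\phi(v)=\ell\le(d+b-m)-m$.
\end{proof}

\subsection{Implementing the Recoloring}\label{sec:implementation}

\noindent\textbf{Data Structures.} Each vertex $v$ keeps the following doubly linked lists, along with their lengths:
\begin{itemize}
\item $N_0(v)$, its mobile neighbors;
\item $N_j(v)$ for $1\le j\le m$, its anchored neighbors in block $j$;
\item $H(v)$, its neighbors of either type in block $\beta(v)$.
\end{itemize}
Each edge has a record that is linked in both directions with its at most four list entries. Given the record, these entries can be brought up to date in $O(1)$ time. We charge the removal of an entry to the step that created it. No list changes when a color changes.

\begin{lemma}\label{lem:time}
A call to $\Recolor(v)$ that makes $s$ switches takes $O(\Delta^{2/3}+s\Delta)$ amortized time, not counting its recursive call.
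\end{lemma}

\begin{proof}
The test in line~\ref{ln:test} takes $O(1)$ time. For mobile $v$ we read $|N_0(v)|$, and for anchored $v$ we use $\ell_{\beta(v)}(v)=|H(v)|+|N_{\beta(v)}(v)|$. A switch takes $O(\Delta)$ time, as we can scan all edges at $v$ to compute its loads and then update their entries.

If line~\ref{ln:move} calls $\Move(v)$, then $v$ is mobile and not stuck, so $|N_0(v)|\le 4m^2$. We compute all the loads
\[
\ell_j(v)=|N_j(v)|+|\{u\in N_0(v):\beta(u)=j\}|
\]
in $O(m^2)$ time. Since $v$ is mobile, moving it changes only $H$-lists. We remove the entries of the edges in the old list $H(v)$ from the $H$-lists of both endpoints, which is already paid for. We then add entries for the neighbors of $v$ in its new block $j$. There are at most $\Delta/m$ of these neighbors, and we find them in $N_j(v)$ and $N_0(v)$. The cost is $O(m^2+\Delta/m)$.

Lines~\ref{ln:color} and~\ref{ln:recurse} involve only the colors of $P_{\beta(v)}$ and the neighbors in $H(v)$. At this point $|H(v)|\le\ell_{\beta(v)}(v)$, which is less than $2b$ if $v$ is anchored and at most $b$ if $v$ is mobile. Both lines therefore take $O(b)$ time, using one counter per color of the block.
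\end{proof}

\subsection{The Final Algorithm}\label{sec:final}

Initially every vertex is anchored, lies in block $1$, and has an arbitrary color of $P_1$. The lists of a vertex are created, in $O(m)$ time, when it receives its first edge. On an update, we create or delete the record of the edge and its list entries. A balanced search tree at each vertex lets us locate the record in $O(1+\log\Delta)$ time. If the update inserts an edge $uv$ with $c(u)=c(v)$, we then call $\Recolor(v)$.

\mainthm*

\begin{proof}
Consider any sequence of $t$ updates. The potential starts at $0$ and is never negative. Adding an edge raises it by at most $2$, and removing an edge does not raise it. By Lemma~\ref{lem:potential}, the total number $S$ of switches is at most $2t/m$.

By Lemma~\ref{lem:correct} and induction, every call $\Recolor(v)$ begins with all monochromatic edges containing $v$, and a call that does not recurse leaves a proper coloring. The same lemma shows that a recursive call begins at a mobile vertex, and that it recurses again only if this vertex has become anchored. Hence every call made during an update, other than the first and the last, performs a switch. It follows that every update terminates with a proper coloring, and that there are at most $2t+S$ calls in all.

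By Lemma~\ref{lem:time}, the total running time is
\[
O\big((2t+S)\,\Delta^{2/3}+S\Delta\big)=O\big(t\,\Delta^{2/3}+t\,\Delta/m\big)=O\big(t\,\Delta^{2/3}\big).\qedhere
\]
\end{proof}

\end{document}
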